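\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem*{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{pro}{Proposition}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ma}{\mathbf}
\newcommand{\mc}{\mathcal}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\St}{\mathrm{St}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The density of rational points on a family of singular del Pezzo surfaces of degree one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We count rational points of height at most $B$, away from the lines, on any split del Pezzo surface of degree one over $\Q$ with two $D_4$ singularities. Their number lies between two constant multiples of $B(\log B)^8$, as Manin's conjecture predicts.
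\end{abstract}

\section{Introduction}

Let $e_1,e_2,e_3$ be distinct integers, and let $X\subset\PP(1,1,2,3)$ be the surface
$$
w^2=(z-e_1ab)(z-e_2ab)(z-e_3ab),
$$
in the coordinates $[a,b,z,w]$. It is a del Pezzo surface of degree one, with singularities of type $D_4$ at $[1,0,0,0]$ and $[0,1,0,0]$. Every split surface over $\Q$ of this degree and type has such an equation. The five lines on $X$ are $a=0$, $b=0$ and $w=z-e_iab=0$. Their complement is the open set $U$ on which $abw\neq0$.

If an integral solution has $p\mid\gcd(a,b,z)$, then the equation forces $p^2\mid z$ and $p^3\mid w$. So each $x\in U(\Q)$ has unique integral coordinates with $a>0$ and $\gcd(a,b,z)=1$. In these coordinates $H(x)=\max\{|a|,|b|,|z|^{1/2}\}$ is an anticanonical height, and we put
$$
N_{U,H}(B)=\#\{x\in U(\Q):H(x)\le B\}.
$$
The minimal desingularisation of $X$ has Picard rank $9$ over $\Q$. Manin's conjecture \cite{FMT} therefore asserts that $N_{U,H}(B)\sim c_{X,H}B(\log B)^8$.

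Among del Pezzo surfaces with at worst $ADE$ singularities, the lowest degree in which the conjecture has been verified is two, by Baier and Browning \cite{BB}. In degree one, Frei, Loughran and Sofos \cite{FLS} have lower bounds of the predicted order for certain smooth surfaces. Colpo, Derenthal and Hwang \cite{CDH} have recently found an asymptotic formula, with main term of order $B^2$, for a surface of Gorenstein index two. They note that the $ADE$ case remains open. For surfaces of type $2D_4$, Munshi \cite{Mu} obtained the upper bound $B^{5/4+\ve}$ in some non-split cases, and Woo \cite{Wo} has counted a thin subset of the rational points asymptotically. The best estimates for $X$ itself are due to Le Boudec \cite{LB}, who showed that
$$
B\ll N_{U,H}(B)\ll B^{1+3/\log\log B}.
$$
He posed the problem of proving the lower bound $B(\log B)^8$. We solve this problem and establish the matching upper bound.

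\begin{thm}
For any distinct integers $e_1,e_2,e_3$, and all sufficiently large $B$, we have
$$
B(\log B)^8\ll N_{U,H}(B)\ll B(\log B)^8.
$$
\end{thm}

As far as we know, these are the first surfaces of degree one, smooth or with $ADE$ singularities, for which the predicted order of magnitude has been confirmed. The theorem holds equally for any other anticanonical height. We do not obtain an asymptotic formula.

The lower bound follows from an elementary sieve, and most of the paper concerns the upper bound. In \S\ref{s:par} we reduce it to a sum of divisor functions over the solutions of
\begin{equation}\label{key}
c_1d_1y_1^2+c_2d_2y_2^2+c_3d_3y_3^2=0,
\end{equation}
where $c_1,c_2,c_3$ are fixed. Browning \cite{Br} counted solutions of equations of this shape by treating them either as lines in $\ma d$ or as conics in $\ma y$. In the second case he offset the number of lattices attached to each conic against the rarity of soluble conics. Le Boudec's bound rests on this method, with the divisor functions estimated pointwise.

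We also use lines and conics, but to average the divisor functions we must count solutions subject to a divisibility condition. This is beyond either approach when all six variables have about the same size, since each line and each conic then carries a bounded number of points on average. That range is the subject of \S\ref{s:cong}. There we convert the congruence modulo $y_3^2$ into an incidence problem for M\"obius transformations modulo $y_3$, and solve it using expansion in $\SL_2$.

\section{Preliminary estimates}

We write $\tau(n)$ for the number of divisors of $n$, and $\omega(n)$ for the number of its distinct prime factors. The letter $p$ is reserved for primes, and $\{i,i',i''\}=\{1,2,3\}$. The number $\ve>0$ is arbitrarily small and need not be the same at each occurrence. Implied constants may depend on $\ve$ and on $e_1,e_2,e_3$.

\subsection{The geometry of numbers}

The following facts are well known; compare Heath-Brown \cite{HB84} and Browning and Heath-Brown \cite{BHB}.

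\begin{lem}\label{geom}
Let $\Lambda\subset\R^n$ be a lattice, let $\mc K$ be a convex body symmetric about the origin, and put $V=\vol(\mc K)/\det\Lambda$.
\begin{enumerate}
\item[(i)] If $n=2$, then $O(1+V)$ points of $\PP^1$ have a representative in $\Lambda\cap\mc K$.
\item[(ii)] If $n=3$, then $O(1+V^{1/3})$ points of any non-singular conic in $\PP^2$ have a representative in $\Lambda\cap\mc K$.
\end{enumerate}
The implied constants are absolute.
\end{lem}

\begin{proof}
If $\Lambda\cap\mc K$ spans $\R^2$, it has $O(V)$ elements by Minkowski's second theorem. This gives (i).

For (ii), a linear change of variables lets us assume that $\mc K\subset[-1,1]^3$ and $\vol(\mc K)\gg1$. It suffices to treat vectors whose last coordinate is largest in modulus. These project to an affine conic in $[-1,1]^2$. Cut this curve into $O(m)$ arcs of length at most $1/m$, along each of which the tangent turns by at most $1/m$. Three vectors projecting to one arc have determinant $O(m^{-3})$. If $m$ is a large multiple of $1+V^{1/3}$, this is less than $\det\Lambda$, and so it vanishes. Each arc therefore contains at most two of our points.
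\end{proof}

\subsection{Sums of the divisor function}

The next result is proved by the method of Erd\H os \cite{Er}; see also Elsholtz and Tao \cite{ET}. It requires only upper bounds as input.

\begin{lem}\label{erdos}
Let $T\ge2$, $C\ge1$ and $0<\delta\le1$. Let $g\ge0$ be multiplicative, with $g(p^\nu)\le C\min\{p^{-1},p^{-2\nu/3}\}$. Let $\mc A$ be a finite sequence of positive integers not exceeding $T^C$. Suppose that for each $k\le T^\delta$ at most $Ag(k)+E$ of its terms are divisible by $k$. Then
$$
\sum_{n\in\mc A}\tau(n)\ll_{C,\delta}A\prod_{p\le T}(1+g(p))+ET^{2\delta}.
$$
\end{lem}

\begin{proof}
Put $Z=T^\delta$. List the prime factors of $n$ in increasing order, with multiplicity. Let $k$ be the longest initial product not exceeding $Z$, and let $p'$ be the next prime, if there is one. If $k=n$ or $p'>Z^{1/2}$, then $\tau(n)\ll\tau(k)\le\#\{m\le Z:m\mid n\}$. The contribution of such $n$ is acceptable.

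Otherwise $k>Z^{1/2}$, and $Z^{1/(r+1)}<p'\le Z^{1/r}$ for an integer $r\ge2$. Hence $\tau(n)\le2^{C(r+1)/\delta}\tau(k)$. Define $\lambda$ by $e^{\lambda/2}=2^{1+C/\delta}$, and put $\alpha=\lambda r/\log Z$.

Suppose that $\alpha\le1/20$, and write $\tau(k)k^\alpha=\sum_{m\mid k}h(m)$. Then $h$ is multiplicative, with $0\le h(m)\le\tau(m)m^\alpha$ and $h(p)=2p^\alpha-1$. Since $k^\alpha\ge e^{\lambda r/2}$, we have
$$
\tau(n)\ll2^{-r}\sum_m h(m),
$$
summed over those $m\le Z$ which divide $n$ and have no prime factor above $Z^{1/r}$. Now $\sum_{p\le Z^{1/r}}(p^\alpha-1)/p\ll_\lambda1$. These $n$ therefore contribute $O(2^{-r}(A\prod_{p\le T}(1+g(p))+EZ^2))$, which we may sum over $r$.

If $\alpha>1/20$, then $p'<e^{20\lambda}$. Thus $k$ takes $O(T^\ve)$ values, each with $g(k)\ll Z^{-1/4}$, and the bound $\tau(n)\ll T^\ve$ suffices.
\end{proof}

\subsection{Sums of Jacobi symbols}

Let $|\alpha_m|,|\beta_n|\le1$, with both sequences supported on odd square-free integers. We shall use the bilinear estimate
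\begin{equation}\label{bil}
\sum_{m\le N_1}\sum_{n\le N_2}\alpha_m\beta_n\Big(\frac mn\Big)\ll N_1N_2\min\{N_1,N_2\}^{-1/32},
\end{equation}
which is a weak form of \cite[Lemma 15]{FK}. The next lemma is a simple version of Heath-Brown's method of linked variables \cite{HB93}.

\begin{lem}\label{graph}
Let $\Gamma$ be a graph on $\{1,\dots,m\}$, and let $\alpha$ be the largest size of a set of vertices no two of which are joined. Let $4\mid N$, and let $\psi$ be a function on $(\Z/N\Z)^m$ with $|\psi|\le1$. Then for $1<s\le2$ we have
$$
\sum_{\ma n\in\N^m}\frac{\psi(\ma n)}{(n_1\cdots n_m)^s}\prod_{\{h,l\}\in\Gamma,\ h<l}\Big(\frac{n_h}{n_l}\Big)\ll_{m,N}(s-1)^{-\alpha},
$$
where $n_1\cdots n_m$ is restricted to be square-free and coprime to $N$.
\end{lem}

\begin{proof}
Fix $\ma n$ modulo $N$, and consider a dyadic box $N_h\le n_h<2N_h$. Let $L$ be the maximum of $\min\{N_h,N_l\}$ over the edges, with $L=1$ if there are none. Apply (\ref{bil}) to an edge attaining the maximum, with the other variables fixed. The symbol itself detects the coprimality of the two variables. Hence the box contributes $O((N_1\cdots N_m)^{1-s}L^{-1/32})$.

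No two of the vertices with $N_h>L$ are joined. So the boxes with a given $L$ contribute $O((s-1)^{-\alpha}(\log2L)^mL^{-1/32})$. We conclude by summing over $L$.
\end{proof}

\subsection{Expansion in $\SL_2$}

Let $\St_p$ be the space of functions of mean zero on $\PP^1(\F_p)$. For square-free $r$ put $\St_r=\bigotimes_{p\mid r}\St_p$. This is a unitary representation of $\PGL_2(\Z/r\Z)$ of dimension $r$, and it is irreducible under $G=\SL_2(\Z/r\Z)$. For a measure $\mu$ we write $\St_r(\mu)=\sum_g\mu(g)\St_r(g)$. If $m\mid r$, a \emph{set of level $m$} in either group is one of the form
$$
\{g: g\xi_p=\xi_p'\text{ for all }p\mid m\},\qquad \xi_p,\xi_p'\in\PP^1(\overline\F_p).
$$

We quote three facts, for square-free $r$ without small prime factors. The first two are due to Varj\'u \cite[Theorem 3 and Lemma 6]{Va}, who builds on Helfgott \cite{He} and Bourgain and Gamburd \cite{BG}.
\begin{enumerate}
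\item[(a)] For each $\ve_0>0$ there is a $\delta>0$ with the following property. Suppose that a probability measure $\nu$ on $G$ has $\|\nu\|_2>|G|^{-1/2+\ve_0}$, and that $\nu(gH)<[G:H]^{-\ve_0}$ for every coset of a proper subgroup $H$. Then $\|\nu*\nu\|_2\ll\|\nu\|_2^{1+\delta}$.
\item[(b)] Let $H$ be a proper subgroup of $G$, and let $m$ be the product of the primes $p\mid r$ for which $H$ does not map onto $\SL_2(\F_p)$. Then $m\ge[G:H]^c$, for an absolute constant $c>0$.
\item[(c)] (Dickson.) A proper subgroup of $\SL_2(\F_p)$ preserves a set of one or two points of $\PP^1(\overline\F_p)$, or else has order at most $120$.
\end{enumerate}

\begin{lem}\label{expand}
For each $\kappa>0$ there exist $\delta_0\in(0,1/10)$ and $p_0\ge5$ with the following property. Let $r$ be square-free, with all its prime factors above $p_0$. Let $\mu\ge0$ be a measure on $\PGL_2(\Z/r\Z)$ of mass at most $1$. Suppose that for all $m\mid r$, each set of level $m$ has measure at most $r^{\delta_0}m^{-\kappa}$. Then $\|\St_r(\mu)\|\ll_\kappa r^{-\delta_0}$.
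\end{lem}

\begin{proof}
First let $\nu$ be a probability measure on $G$ giving mass at most $m^{-\kappa/2}$ to each set of level $m$, for all $m\mid r$. We claim that
\begin{equation}\label{gap}
\|\St_r(\lambda)\|\ll r^{-\delta_1}\qquad(0\le\lambda\le\nu),
\end{equation}
for some $\delta_1=\delta_1(\kappa)>0$.

With $H$ and $m$ as in (b), it follows from (c) that each coset $gH$ is covered by $120^{\omega(m)}$ sets of level $m$. If $p_0$ is large, we deduce that $\nu(gH)\le m^{-\kappa/4}<[G:H]^{-\ve_0}$, for some $\ve_0=\ve_0(\kappa)\le1/12$. Put $\tilde\nu(g)=\nu(g^{-1})$. The convolution powers $\nu_n=(\tilde\nu*\nu)^{*n}$ inherit the bound on cosets, and in particular $\|\nu_1\|_2\le|G|^{-\ve_0/2}$. Repeated use of (a) gives an $n=n(\kappa)$ with $\|\nu_n\|_2\ll|G|^{-1/2+\ve_0}$. By Plancherel's formula,
$$
r\|\St_r(\lambda)\|^{4n}\le|G|\,\|(\tilde\lambda*\lambda)^{*n}\|_2^2\le|G|\,\|\nu_n\|_2^2\ll r^{1/2}.
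$$
This proves (\ref{gap}).

Now split $\mu$ according to the square class of the determinant, translate each part and lift it to $G$. At the cost of a factor $2^{\omega(r)}$, we may thus assume that $\mu$ is a measure on $G$. We remove pieces from $\mu$ until the remainder $\mu'$ has mass below $r^{-2\delta_0}$. At each step we remove the restriction of $\mu'$ to a set $E$, of level $m$ say, chosen to maximise $\mu'(E)m^{\kappa/2}$. Since $m=1$ is allowed, we have
$$
r^{-2\delta_0}\le\mu'(E)m^{\kappa/2}\le r^{\delta_0}m^{-\kappa/2},
$$
whence $m\le r^{6\delta_0/\kappa}$.

By maximality, the normalised image of this piece modulo $r/m$ satisfies the hypothesis imposed on $\nu$. Splitting the piece into at most $m^3$ classes modulo $m$ and applying (\ref{gap}), we find that it contributes $O(m^3\mu'(E)(r/m)^{-\delta_1})$ to the operator norm. Altogether
$$
\|\St_r(\mu)\|\ll2^{\omega(r)}\big(r^{-2\delta_0}+r^{-\delta_1+O(\delta_0/\kappa)}\big),
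$$
which suffices if $\delta_0$ is small enough.
\end{proof}

From now on $\delta_0$ and $p_0$ are the absolute constants belonging to $\kappa=1/1200$.

\section{The congruence $z_1x_2^2\equiv cz_2x_1^2\pmod{q^2}$}\label{s:cong}

Let $q$ be square-free, with all its prime factors above $p_0$. Let $c\in\Z$ and $K\in\N$ be coprime to $q$, and let $R\ge1$. Given sets $\mc W\subset(\Z/K\Z)^4$ and $\mc R\subset[-Rq,Rq]^4$, let $\mc N$ be the number of $(\ma x,\ma z)\in\mc R\cap\Z^4$ with residue in $\mc W$ such that
\begin{equation}\label{cong}
z_1x_2^2\equiv cz_2x_1^2\pmod{q^2}
\end{equation}
and
$$
\gcd(x_1x_2z_1z_2,q)=1,\qquad\gcd(x_1,x_2)\le R,\qquad\gcd(z_1,z_2)\le R.
$$

\begin{pro}\label{crit}
Put $\gamma=\delta_0/400$, and let $\mc R^+$ be the open $q^{1-\gamma}$-neighbourhood of $\mc R$. Then
$$
\mc N\ll\frac{\vol(\mc R^+)}{q^2}\cdot\frac{\#\mc W}{K^4}+(RK)^9q^{2-\gamma},
$$
with an absolute implied constant.
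\end{pro}

The use of expansion to count incidences with M\"obius transformations is due to Bourgain \cite{Bo}. To show that our transformations avoid subgroups we exploit multiplication by primes, a symmetry also used by Einsiedler, Luethi and Shah \cite{ELS} in their work on rational points on horocycles.

Since $\mc N\ll R^4q^4$, we may assume that $q$ is large and that $K\le q^{1/4}$. We put $Q=q^{2\gamma}$.

\subsection{Reduction to M\"obius transformations}

For $\rho\in(\Z/q\Z)^*$ let
$$
L_\rho=\{\ma x\in\Z^2:x_1\equiv\rho x_2\ (\mathrm{mod}\ q)\}.
$$
Let $\beta_\rho$ be a matrix of determinant $q$ whose columns form a reduced basis of $L_\rho$, and put $\beta_\rho'=\beta_{c\rho^2}$. Every solution has $\ma x\in L_\rho$ and $\ma z\in L_{c\rho^2}$ for a unique $\rho$. We call $\rho$ \emph{good} if all entries of $\beta_\rho$ and $\beta_\rho'$ have modulus at most $Qq^{1/2}$.

If $\rho$ is not good, one of the two lattices contains a non-zero vector of length $O(q^{1/2}/Q)$. A vector with $\gcd(x_2,q)=m$ lies in at most $m$ of the $L_\rho$, and in none unless $m\mid x_1$. The map $\rho\mapsto c\rho^2$ has fibres of size $O(q^\ve)$. Hence $O(q^{1+\ve}Q^{-2})$ values of $\rho$ are not good. Each has $q$ lifts modulo $q^2$. Once the lift $x_1/x_2$ is fixed, Lemma \ref{geom}(i) and the bounds on the common factors leave $O(R^3)$ choices for each of $\ma x$ and $\ma z$. These $\rho$ therefore contribute $O(R^6q^{2+\ve}Q^{-2})$ to $\mc N$, which is acceptable.

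Fix an integer representing $\rho$, and write $\ma x=\beta_\rho\ma s$ and $\ma z=\beta_\rho'\ma t$. Suppose that $\gcd(x_1x_2z_1z_2,q)=1$, and put
$$
x_1/x_2\equiv\rho+q\alpha,\qquad z_1/z_2\equiv c\rho^2+q\alpha'\pmod{q^2}.
$$
Then (\ref{cong}) says that $\alpha'\equiv2c\rho\alpha\pmod q$. The map $\ma x\mapsto((x_1-\rho x_2)/q,x_2)$ is an isomorphism $L_\rho\to\Z^2$. So $\alpha$ is an invertible M\"obius function of the class $[\ma s]\in\PP^1(\Z/q\Z)$, and likewise $\alpha'$ is one of $[\ma t]$. Thus there is a $g_\rho\in\PGL_2(\Z/q\Z)$ for which (\ref{cong}) is equivalent to
\begin{equation}\label{mob}
g_\rho[\ma s]=[\ma t].
\end{equation}
The classes $[\ma s]$ that arise omit only one point of each $\PP^1(\F_p)$, so this property determines $g_\rho$.

\subsection{Non-concentration}

\begin{lem}\label{noncon}
Let $r\mid q$, and let $E\subset\PGL_2(\Z/q\Z)$ be a set of level $r$. Then the number of good $\rho$ with $g_\rho\in E$ is $O(qQ^{12}r^{-1/1200})$.
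\end{lem}

\begin{proof}
For $Q\le P\le q$, let $\Pi$ be the set of primes in $(P,2P]$ which do not divide $q$. Then $\#\Pi\gg P/\log q$. Given $\rho$ and primes $n_i\in\Pi$, we write $\beta_i,\beta_i',g_i$ for the objects attached to $n_i\rho$, and we put
$$
h_{ij}=\beta_j^{-1}\diag(n_j,n_i)\beta_i,\qquad h_{ij}'=\beta_j'^{-1}\diag(n_j^2,n_i^2)\beta_i'.
$$
The matrix $\diag(n_j,n_i)$ maps $L_{n_i\rho}$ into $L_{n_j\rho}$. Hence $h_{ij}$ is integral, with determinant $n_in_j$. Similarly $h_{ij}'$ is integral, with determinant $(n_in_j)^2$. If $n_i\rho$ and $n_j\rho$ are good, the entries are $O(PQ^2)$ and $O(P^2Q^2)$ respectively. The two diagonal matrices together preserve (\ref{cong}), and so
\begin{equation}\label{equiv}
g_jh_{ij}=h_{ij}'g_i\quad\text{in }\PGL_2(\Z/q\Z).
\end{equation}

\emph{Step 1.} We show that for $m\mid q$ and $g\in\PGL_2(\Z/m\Z)$,
\begin{equation}\label{atom}
\#\{\rho\text{ good}:g_\rho\equiv g\ (\mathrm{mod}\ m)\}\ll q^{1+\ve}Q^2m^{-1/4}.
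\end{equation}
Take $P=c_0m^{1/4}/Q$, with $c_0$ a small constant. If $P<Q$ there is nothing to prove.

Suppose that $n_i\rho$ and $n_j\rho$ are both counted in (\ref{atom}), with $n_i\ne n_j$. By (\ref{equiv}), $h_{ij}$ and $h_{ij}'$ are conjugate in $\PGL_2(\Z/m\Z)$. Therefore
$$
n_in_j(\tr h_{ij})^2\equiv(\tr h_{ij}')^2\pmod m.
$$
Both sides are $O(P^4Q^4)=O(c_0^4m)$, so they are equal. As $n_in_j$ is not a square, we get $\tr h_{ij}=0$. This says that $\tr(A_j^{-1}A_i)=0$, where $A_i=\diag(1,n_i)\beta_i$. In other words, the invertible matrices $A_i$ and $A_j$ are orthogonal for the quadratic form $\det$ on $M_2(\Q)$.

This space has dimension four. So for each $\rho$ there are at most four $n\in\Pi$ such that $n\rho$ is counted. Summing over $\rho$, we bound the left side of (\ref{atom}) by $4q/\#\Pi$, as required.

\emph{Step 2.} Let $E$ be defined by the points $\xi_p,\xi_p'$. From now on we take $P=r^{1/400}$. We may assume that $P\ge Q$, since the lemma is trivial otherwise. Fix distinct $n_i,n_j\in\Pi$, and a divisor $m>r^{1/4}$ of $r$. We show that
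\begin{equation}\label{fix}
\#\{\rho: n_i\rho,n_j\rho\text{ good},\ h_{ij}\xi_p=\xi_p\text{ for all }p\mid m\}\ll qQ^4/P.
\end{equation}

All these $h_{ij}$ lie in the set $\mc H$ of integer matrices which have entries at most $C_0P^3$ in modulus and preserve the line $\xi_p$ modulo $p$ for every $p\mid m$. Here $C_0$ is an absolute constant. Take any four products of two elements of $\mc H$. They are linearly dependent modulo each $p\mid m$, so their $4\times4$ determinant is divisible by $m$. This determinant is $O(P^{24})=O(r^{3/50})$, and so it vanishes.

The span of $\mc H$ contains the identity. It follows that this span either has dimension at most two or is a three-dimensional subalgebra of $M_2(\Q)$. In both cases the elements of $\mc H$ have a common eigenvector in $\PP^1(\overline\Q)$. Reduce it modulo a prime above $n_j$, to obtain a non-zero vector $\ma e\in\overline\F_{n_j}^{\,2}$ independent of $\rho$. If $h_{ij}\ma e=\lambda\ma e$, then
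$$
\lambda\beta_j\ma e=\diag(0,n_i)\beta_i\ma e.
$$
If $\lambda\ne0$, the first row of $\beta_j$ annihilates $\ma e$. If $\lambda=0$, the second row of $\beta_i$ does. In either case a row of $\beta_i$ or $\beta_j$ lies in a fixed lattice of index at least $P$.

The rows are primitive vectors, since each coordinate maps $L_\rho$ onto $\Z$. By Lemma \ref{geom}(i), there are $O(qQ^2/P)$ choices for the row in question. It has length $\gg q^{1/2}/Q$, because the determinant is $q$. The determinant also fixes the other row up to a multiple of this one, which leaves $O(Q^2)$ choices. The matrix determines $\rho$, and (\ref{fix}) follows.

\emph{Step 3.} Let $\mc G$ be the set counted in the lemma. By H\"older's inequality, there are at least $(\#\Pi\cdot\#\mc G)^3/q^2$ quadruples $(\rho,n_0,n_1,n_2)$ with $n_0\rho,n_1\rho,n_2\rho\in\mc G$. Let $r_{ij}$ be the product of the primes $p\mid r$ for which $h_{ij}\xi_p=\xi_p$. By (\ref{fix}), the quadruples in which two of the $n_i$ coincide, or in which one of $r_{01},r_{02},r_{12}$ exceeds $r^{1/4}$, number $O((\#\Pi)^3q^{1+\ve}Q^4/P)$.

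For any other quadruple, let $m\ge r^{1/4}$ be the product of the primes $p\mid r$ not dividing $r_{01}r_{02}r_{12}$. Since $h_{12}h_{01}=n_1h_{02}$, the points
$$
\xi_p,\qquad h_{01}^{-1}\xi_p,\qquad h_{02}^{-1}\xi_p
$$
are distinct for each $p\mid m$. By (\ref{equiv}), $g_0$ sends them to $\xi_p'$, $h_{01}'^{-1}\xi_p'$ and $h_{02}'^{-1}\xi_p'$. Hence $g_0$ modulo $m$ is determined by $m$ and the matrices $h_{01},h_{02},h_{01}',h_{02}'$. There are $O(q^\ve P^{24}Q^{32})$ choices for these. By (\ref{atom}), the number of such quadruples is
$$
\ll(\#\Pi)^3q^{1+\ve}P^{24}Q^{34}r^{-1/16}=(\#\Pi)^3q^{1+\ve}Q^{34}/P.
$$
We conclude that $(\#\mc G)^3\ll q^{3+\ve}Q^{34}/P$, which proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{crit}}

For good $\rho$ we have $|\ma s|,|\ma t|\ll RQq^{1/2}$. Tile the plane with squares of side $S=q^{1/2}Q^{-2}$. By a \emph{cell} we mean the set of vectors in one square and one class modulo $K$ which are non-zero modulo every $p\mid q$. Only $O((RKQ^3)^4)$ pairs of cells $(\mc C,\mc C')$ can occur.

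For such a pair, let $\mc G(\mc C,\mc C')$ be the set of good $\rho$ for which $\beta_\rho\mc C\times\beta_\rho'\mc C'$ contains a point of $\mc R$ with residue in $\mc W$. For $\xi\in\PP^1(\Z/q\Z)$, let $f(\xi)$ be the number of $\ma s\in\mc C$ with $[\ma s]=\xi$. Define $f'$ from $\mc C'$ in the same way. The space of functions on $\PP^1(\Z/q\Z)$, with counting measure, is the orthogonal sum of the $\St_r$ for $r\mid q$. Write $f_r,f_r'$ for the components. By (\ref{mob}), the good $\rho$ contribute at most
\begin{equation}\label{spec}
\sum_{\mc C,\mc C'}\ \sum_{r\mid q}\ \sum_{\rho\in\mc G(\mc C,\mc C')}\langle\St_r(g_\rho)f_r,f_r'\rangle
\end{equation}
to $\mc N$.

Suppose first that $r>q^{1/10}$, so that $r^{\delta_0}>Q^{20}$. By Lemma \ref{noncon}, we may apply Lemma \ref{expand} to the measure which gives mass $1/q$ to $g_\rho$ modulo $r$, for each $\rho\in\mc G(\mc C,\mc C')$. The quantity $\|f\|^2$ counts pairs of vectors in $\mc C$ whose determinant is a multiple of $q$. There are $O(R^2Q^2)$ possible multiples. By the divisor bound, each arises $O((R^2Q^2q)^{1+\ve})$ times. Thus $\|f\|^2,\|f'\|^2\ll R^5Q^4q^{1+\ve}$, and these $r$ contribute
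$$
\ll(RKQ^3)^4\cdot qQ^{-20}\cdot R^5Q^4q^{1+\ve}\ll(RK)^9q^{2-\gamma}.
$$

Next suppose that $1<r\le q^{1/10}$. A point of $\PP^1(\Z/r\Z)$ comprises $\varphi(r)$ classes of vectors modulo $r$. By M\"obius inversion over the divisors of $q/r$, the number of $\ma s\in\mc C$ lying over it is independent of the point, up to an error $O(q^\ve rS)$. Constant functions have no component in $\St_r$. Hence
$$
\|f_r\|^2\ll q^\ve\cdot q\cdot(r/q)^2(rS)^2\ll q^{2/5+\ve},
$$
and similarly for $f_r'$. These $r$ contribute $O((RKQ^3)^4q^{7/5+\ve})$, which is acceptable.

Finally, for $r=1$ the inner product in (\ref{spec}) is
$$
\frac{\#\mc C\cdot\#\mc C'}{\#\PP^1(\Z/q\Z)}\ll\frac{S^4}{K^4q}.
$$
Fix a good $\rho$. The map $(\beta_\rho,\beta_\rho')$ takes pairs of squares to disjoint sets of volume $S^4q^2$ and diameter $O(q/Q)$. Those which meet $\mc R$ lie in $\mc R^+$. The same map permutes the classes modulo $K$. So $\rho$ belongs to $\mc G(\mc C,\mc C')$ for at most $\vol(\mc R^+)\#\mc W/(S^4q^2)$ pairs of cells. Summing over $\rho$ gives the first term in Proposition \ref{crit}, and completes its proof.

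\section{Passage to the descent equation}\label{s:par}

Put $\ell_0=v$ and $\ell_i=u-e_iv$ for $i=1,2,3$. Let $\mc P$ be the set of coprime pairs $(u,v)\in\Z\times\N$ with $\ell_1\ell_2\ell_3\ne0$. For such a pair, let $\Delta$ be the square-free integer for which $\ell_1\ell_2\ell_3/\Delta$ is a square.

\begin{lem}\label{param}
$N_{U,H}(B)$ is twice the number of $(u,v,n,a,b)\in\mc P\times\N^2\times\Z$ with
$$
ab=v\Delta n^2,\qquad\gcd(a,b,\Delta n)=1,\qquad a,|b|\le B,\qquad|u\Delta|n^2\le B^2.
$$
\end{lem}

\begin{proof}
Given a point of $U(\Q)$, write $z/(ab)=u/v$ in lowest terms. Then $z=um$ and $ab=vm$ for an integer $m\ne0$. The equation of $X$ becomes $w^2=m^3\ell_1\ell_2\ell_3$. This has two solutions $w$ if $m=\Delta n^2$ for some $n\in\N$, and none otherwise. Since $\gcd(u,v)=1$, the condition $\gcd(a,b,z)=1$ is equivalent to $\gcd(a,b,m)=1$.
\end{proof}

For $i=1,2,3$ we write
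$$
\ell_i=d_iy_i^2,\qquad d=|d_1d_2d_3|,\qquad Y=y_1y_2y_3,
$$
with $d_i$ square-free and $y_i\in\N$. Then (\ref{key}) holds with $(c_1,c_2,c_3)=(e_2-e_3,e_3-e_1,e_1-e_2)$. Fix $M\in\N$ divisible by $8c_1c_2c_3$ and by all primes up to $p_0$. We have
\begin{equation}\label{gcd}
\gcd(v,\ell_i)=1,\qquad\gcd(\ell_i,\ell_{i'})\mid M.
\end{equation}
In particular $\Delta\mid d$ and $d\ll|\Delta|$. Put $\|u,v\|=\max\{|u|,v\}$ and
$$
W(u,v)=\frac{\log(2\|u,v\|/v)}{(d\,\|u,v\|)^{1/2}}.
$$

\begin{lem}\label{reduce}
We have
$$
N_{U,H}(B)\ll B\sum_{(u,v)\in\mc P,\ \|u,v\|\le B^2}W(u,v)\tau(vd).
$$
\end{lem}

\begin{proof}
Fix $(u,v)$ in Lemma \ref{param}. Each prime factor of $\Delta n$ divides exactly one of $a$ and $b$. Hence $a=v_1\Delta_1n_1^2$ and $|b|=v_2\Delta_2n_2^2$, where $v=v_1v_2$, $|\Delta|=\Delta_1\Delta_2$ and $n=n_1n_2$. There are at most $\tau(v)\tau(d)=\tau(vd)$ choices for $v_1$ and $\Delta_1$. The height conditions give
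$$
n_h\le N_h=\Big(\frac B{v_h\Delta_h}\Big)^{1/2}\quad(h=1,2),\qquad n_1n_2\le Z=\frac B{(|\Delta|\,\|u,v\|)^{1/2}}.
$$
In particular $\|u,v\|\le B^2$. The number of $(n_1,n_2)\in\N^2$ is at most the area of the corresponding region in the positive quadrant. This area is $Z(1+\log(N_1N_2/Z))\ll BW(u,v)$.
\end{proof}

\section{The lower bound}

Let $p_1\ge M$ be a large constant, and let $M_1$ be the product of the primes up to $p_1$. Let $T$ be a power of $2$ with $T_0\le T\le B^{1/10}$, where $T_0$ is large in terms of $p_1$. Choose positive integers $y_1,y_2,y_3,k_0,k_1,k_2,k_3$, and put $Y=y_1y_2y_3$ and $k=k_0k_1k_2k_3$. We require $K=Yk$ to be square-free, coprime to $M_1$, and at most $T^{1/10}$.

Let $C=1+2\max|e_i|$, and let $c>0$ be a small constant. We consider the integer points of the box
$$
CT<u\le2CT,\qquad T<v\le2T,\qquad1\le n_1\le N_1,\qquad1\le n_2\le N_2,
$$
where $N_1=c(B/k)^{1/2}$ and $N_2=cY(Bk)^{1/2}T^{-2}$. In this box $T\le\ell_i\ll T$. Moreover $N_1,N_2\ge T^2$ once $B$ is large.

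Put $L=M_1K^3$. We impose the following conditions modulo $L$:
\begin{itemize}
\item $(u,v)\equiv(1,0)\pmod{M_1}$ and $\gcd(n_1n_2,L)=1$;
\item $p^2\,\|\,\ell_i$ and $p\nmid v$ for $p\mid y_i$, where $i=1,2,3$;
\item $p\,\|\,\ell_i$ and $p\nmid v$ for $p\mid k_i$, where $i=1,2,3$;
\item $p\mid v$ and $p\nmid u$ for $p\mid k_0$.
\end{itemize}
The proportion of classes that satisfy them is $\gg_{p_1}(\varphi(K)/K)^4/(Y^2k)$.

Within each class we discard the points for which some prime $p\nmid L$ satisfies one of
$$
p^2\mid\ell_i,\qquad p\mid\gcd(u,v),\qquad p\mid\gcd(n_1n_2,v\ell_1\ell_2\ell_3),\qquad p\mid\gcd(n_1,n_2).
$$
The first condition needs $p\ll T^{1/2}$, and removes a proportion $O(p^{-2}+L/T)$ of the class. The next two need $p\ll T$, and remove $O((p^{-1}+L/T)^2)$. The last needs $p\le N=\min\{N_1,N_2\}$, and removes $O((p^{-1}+L/N)^2)$. Since $L\le M_1T^{3/10}$, the total proportion removed is $O(1/p_1)+O_{p_1}(T^{-1/5})$. This is less than $1/2$ if $p_1$ and $T_0$ are large enough. The number of surviving points is therefore
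$$
\gg\frac{T^2N_1N_2}{Y^2k}\Big(\frac{\varphi(K)}K\Big)^4\gg\frac{B\varphi(K)^4}{K^5}.
$$

For each of these we have $(u,v)\in\mc P$. The $\ell_i$ are pairwise coprime, the $\ell_i/y_i^2$ are square-free, and $\Delta=\ell_1\ell_2\ell_3/Y^2$. Furthermore $v,\Delta,n_1,n_2$ are pairwise coprime. Put
$$
n=n_1n_2,\qquad a=kn_1^2,\qquad b=v\Delta n_2^2/k.
$$
Then $\gcd(a,b,\Delta n)=1$. We also have $a,b\ll c^2B$ and $u\Delta n^2\ll c^4B^2$. So for small $c$ we obtain a tuple counted in Lemma \ref{param}.

This tuple determines all our choices. Indeed $(u,v)$ determines $T$ and the $y_i$, while $a$ determines $k$ and $n_1$, and $k_h=\gcd(k,\ell_h)$ for $0\le h\le3$. Each $K$ arises from $7^{\omega(K)}$ choices of the $y_i$ and $k_h$. Hence
$$
N_{U,H}(B)\gg B\sum_T\sum_{\substack{K\le T^{1/10}\\ \gcd(K,M_1)=1}}\frac{\mu^2(K)7^{\omega(K)}\varphi(K)^4}{K^5}\gg B\sum_T(\log T)^7,
$$
by the standard mean value estimate for multiplicative functions. The right side is $\gg B(\log B)^8$, which proves the lower bound.

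\section{The upper bound}

Let $\sigma>0$ be a small absolute constant, to be chosen in \S\ref{s:last}, and put $\delta=\sigma/10$. To each $(u,v)\in\mc P$ we attach an index $j\in\{0,1,2,3\}$ for which $|\ell_j|$ is least. We also attach powers of two $T\ge2$ and $\theta\le1$, with
$$
T/2\le\|u,v\|<T,\qquad\theta T/2\le|\ell_j|<\theta T.
$$
There is one exception: if $j=0$ and $\theta<T^{-\delta}$, we replace $\theta$ by the least power of two that is at least $T^{-\delta}$. Let $\mc S=\mc S(T,\theta,j)$ be the set of pairs with given $T,\theta,j$.

Any two of the four linear forms are independent, so $|\ell_h|\asymp T$ on $\mc S$ for $h\ne j$. It follows that
\begin{equation}\label{W}
W(u,v)\ll\theta^{-1/10}(dT)^{-1/2},\qquad W(u,v)\ll\theta^{-1/2}YT^{-2}.
\end{equation}

\begin{pro}\label{main}
We have
$$
\sum_{(u,v)\in\mc S}W(u,v)\tau(vd)\ll\theta^{1/15}(\log T)^7.
$$
\end{pro}

Summing over $j$, $\theta$ and $T\ll B^2$, we see from Lemma \ref{reduce} that this implies the upper bound in the theorem. In proving it we may assume that $T$ is large.

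\subsection{Three fibrations}

By (\ref{gcd}), any divisor $k$ of $vd$ can be written as
\begin{equation}\label{fac}
k=mk_0k_1k_2k_3,\qquad m\mid M^3,\quad k_0\mid v,\quad k_i\mid d_i,\quad\gcd(k_1k_2k_3,M)=1.
\end{equation}
Here $k_0,\dots,k_3$ are pairwise coprime. A given $k$ has $O(4^{\omega(k)})$ such factorisations.

\begin{lem}\label{lines}
For fixed $\ma y$, the number of $(u,v)\in\mc S$ with $k\mid vd$ is
$$
\ll4^{\omega(k)}\Big(1+\frac{\theta T^2}{kY^2}\Big).
$$
\end{lem}

\begin{proof}
Fix (\ref{fac}). The conditions $k_0\mid v$ and $k_iy_i^2\mid\ell_i$ define a lattice whose index is divisible by each of the four moduli. If it meets $\mc S$, then by (\ref{gcd}) its index is $\gg kY^2$. We apply Lemma \ref{geom}(i) to the region $|u|,|v|\le T$, $|\ell_j|\le\theta T$.
\end{proof}

Next we fix $\ma d$. Put
$$
r(\ma d)=\prod_{i=1}^3\ \prod_{p\mid d_i,\ p\nmid M}\Big(1+\Big(\frac{-c_{i'}c_{i''}d_{i'}d_{i''}}p\Big)\Big),\qquad\varrho(p)=1+\sum_{i=1}^3\Big(\frac{d_{i'}d_{i''}}p\Big).
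$$
Let $g_1$ be multiplicative, with $g_1(p^\nu)=\varrho(p)p^{-\nu}$ for $p\nmid Md$. We take $g_1(p^\nu)=p^{-2\nu/3}$ for $p\mid M$, and $g_1(p^\nu)=0$ for the remaining primes.

\begin{lem}\label{conics}
For fixed $\ma d$, the number of $(u,v)\in\mc S$ with $k\mid v$ is
$$
\ll r(\ma d)\big(4^{\omega(k)}+g_1(k)\theta^{1/6}(T/d)^{1/2}\big).
$$
\end{lem}

\begin{proof}
The pair $(u,v)$ is determined by the point $[\ma y]$ on the conic (\ref{key}). The numbers $\eta_i=(|d_i|/T)^{1/2}y_i$ are $O(1)$. If $j\neq0$ then $\eta_j\ll\theta^{1/2}$. If $j=0$ then $\eta_1^2-\eta_2^2\ll\theta$, whence $\eta_1-\eta_2\ll\theta^{1/2}$. So $\ma y$ lies in a symmetric convex body of volume $O(\theta^{1/2}T^{3/2}d^{-1/2})$.

If $p\mid d_i$ and $p\nmid M$, then $p\nmid\ell_{i'}\ell_{i''}$. In this case (\ref{key}) confines $\ma y$ to lattices of index $p$, whose number is the corresponding factor of $r(\ma d)$.

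Now let $p^\nu\,\|\,k$ with $k\mid v$. Then $p\nmid\ell_1\ell_2\ell_3$, and
\begin{equation}\label{eqsq}
d_1y_1^2\equiv d_2y_2^2\equiv d_3y_3^2\pmod{p^\nu}.
\end{equation}
If $p\mid M$, this places $\ma y$ on $O(1)$ lattices of index $p^{2\nu}$. If $p\nmid M$, Hensel's lemma shows that $\ma y\equiv\lambda\ma y_0\pmod{p^\nu}$ for a unit $\lambda$. Here $\ma y_0\in\Z_p^3$ represents one of the $\varrho(p)$ projective points at which (\ref{eqsq}) is an equality. As $c_1+c_2+c_3=0$, the vector $\ma y_0$ lies on the conic. Substituting $\ma y=\lambda\ma y_0+p^\nu\ma h$ into (\ref{key}), we find that $\sum_ic_id_iy_{0,i}y_i\equiv0\pmod{p^{2\nu}}$. Thus $\ma y$ lies on one of $\varrho(p)$ lattices of index $p^{3\nu}$.

We combine these conditions by the Chinese remainder theorem, and apply Lemma \ref{geom}(ii).
\end{proof}

Finally we fix $d_1,d_2,y_3$. Put
$$
\chi(p)=\Big(\frac{-c_1c_2d_1d_2}p\Big),\qquad\chi'(p)=\Big(\frac{d_1d_2}p\Big),\qquad r_2(y_3)=\prod_{p\mid y_3,\ p\nmid M}(1+\chi(p)).
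$$
Let $g_2$ be multiplicative, with $g_2(p^\nu)=(2+\chi(p)+\chi'(p))p^{-\nu}$ for $p\nmid Md_1d_2$. We take $g_2(p^\nu)=p^{-\nu}$ for $p\mid M$, and $g_2(p^\nu)=0$ for the remaining primes. Put $\theta'=\theta$ if $j=3$, and $\theta'=\theta^{1/2}$ otherwise.

\begin{lem}\label{binary}
For fixed $d_1,d_2,y_3$, the number of $(u,v)\in\mc S$ with $k\mid vd_3$ is
$$
\ll r_2(y_3)\Big(4^{\omega(k)}+g_2(k)\frac{\theta'T}{|d_1d_2|^{1/2}y_3^2}\Big).
$$
\end{lem}

\begin{proof}
The pair $(u,v)$ is determined by $[y_1,y_2]\in\PP^1$. For $j\ne3$ we constrain $\eta_1,\eta_2$ as in the previous proof. For $j=3$ we have $\eta_1,\eta_2\asymp1$, and (\ref{key}) gives $|c_1|^{1/2}\eta_1-|c_2|^{1/2}\eta_2\ll\theta$. In all cases $(y_1,y_2)$ lies in a symmetric convex body of area $O(\theta'T|d_1d_2|^{-1/2})$.

In (\ref{fac}) we now have $k_1=k_2=1$, and
\begin{equation}\label{two}
d_1y_1^2\equiv d_2y_2^2\pmod{k_0},\qquad c_1d_1y_1^2+c_2d_2y_2^2\equiv0\pmod{k_3y_3^2}.
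\end{equation}
A prime $p\nmid M$ which divides either modulus cannot divide $\ell_1\ell_2$. At such a prime the first congruence gives $1+\chi'(p)$ lattices and the second gives $1+\chi(p)$. The index of each is the relevant power of $p$. If $p$ divides both $k_3$ and $y_3$, the factor $1+\chi(p)$ is already present in $r_2(y_3)$, and $g_2(p)\ge1/p$ unless $r_2(y_3)=0$.

Suppose instead that $p\mid M$. If a high power of $p$ divides either modulus, then (\ref{gcd}) bounds the $p$-adic valuations of $y_1$ and $y_2$. We therefore obtain $O(1)$ lattices, whose index falls short of that power by at most a bounded factor. The result now follows from Lemma \ref{geom}(i).
\end{proof}

We can now dispose of the case $\theta<T^{-\delta}$, in which $j\ne0$ and $W\ll(dT)^{-1/2}$. Restrict $Y$ to a dyadic interval $[Y_0,2Y_0)$, so that $d\asymp D=\theta T^3/Y_0^2$. Lemmas \ref{lines} and \ref{conics}, with $k=1$, bound the contribution to Proposition \ref{main} by
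$$
T^\ve\min\Big\{\frac{\theta^{1/2}T}D+\theta^{1/2},\ \Big(\frac DT\Big)^{1/2}+\theta^{1/6}\Big\}\ll T^\ve\theta^{1/6}.
$$
Summed over $Y_0$, this is $O(\theta^{1/15})$.

From now on $\theta\ge T^{-\delta}$. By symmetry we may restrict attention to pairs with $y_3\le y_1,y_2$. We treat four ranges, and in each we apply Lemma \ref{erdos} with moduli $k\le T^\delta$. We put $s=1+1/\log T$.

\subsection{Proof of Proposition \ref{main}: $Y\le T^{1-\sigma}$}

For fixed $\ma y$, Lemmas \ref{erdos} and \ref{lines} give
$$
\sum\tau(vd)\ll\theta T^2Y^{-2}(\log T)^4+T^{2\delta+\ve}.
$$
By (\ref{W}), this range contributes
$$
\ll\sum_{\ma y:\,Y\le T^{1-\sigma}}\Big(\frac{\theta^{1/2}(\log T)^4}Y+YT^{3\delta-2}\Big)\ll\theta^{1/2}(\log T)^7+T^{-\sigma}.
$$
Since $\theta\ge T^{-\delta}$, this is acceptable.

\subsection{Proof of Proposition \ref{main}: $Y\ge T^{1+\sigma}$}

Here $d\ll T^{1-2\sigma}$. For fixed $\ma d$ we sum $\tau(v)$ by Lemmas \ref{erdos} and \ref{conics}, and we use the first bound in (\ref{W}). The error terms total
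$$
\ll T^{3\delta}\sum_{\ma d:\,d\ll T^{1-2\sigma}}(dT)^{-1/2}\ll T^{-\sigma/2}.
$$
The main terms total $O(\theta^{1/15}\Sigma_1)$, where
$$
\Sigma_1=\sum_{\ma d}\frac{\tau(d_1)\tau(d_2)\tau(d_3)r(\ma d)}{d^s}\prod_{p\nmid Md}\Big(1+\frac{\varrho(p)}{p^s}\Big).
$$
All terms are non-negative. We have therefore extended the sum to all square-free $d_i$ with $\gcd(d_i,d_{i'})\mid M$. It remains to show that $\Sigma_1\ll(\log T)^7$.

Fix the sign of each $d_i$ and its greatest common divisor with $M$. Let $d_i^\flat>0$ be the part of $d_i$ coprime to $M$. Then
$$
r(\ma d)\prod_{i=1}^3\tau(d_i^\flat)=\prod_{i=1}^3\ \sum_{a_ia_i'b_ib_i'=d_i^\flat}\Big(\frac{-c_{i'}c_{i''}d_{i'}d_{i''}}{b_ib_i'}\Big).
$$
The Euler product expands as
$$
\sum_{f_0,f_1,f_2,f_3}\frac1{(f_0f_1f_2f_3)^s}\prod_{i=1}^3\Big(\frac{d_{i'}d_{i''}}{f_i}\Big),
$$
where $f_0f_1f_2f_3$ is square-free and coprime to $Md$.

Call $a_i,a_i',b_i,b_i'$ the variables of index $i$. Two $b$-variables of different indices meet in two Jacobi symbols, whose product depends only on their classes modulo $4$. Hence we have a sum of the type in Lemma \ref{graph}, with $N=M$ and sixteen variables. Each $a$-variable is joined to the $b$-variables of the other two indices. For $i\ge1$, the variable $f_i$ is joined to the eight variables of index $i'$ or $i''$. The variable $f_0$ is isolated.

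Consider a set of variables which omits $f_0$ and contains no edge. If it contains two of $f_1,f_2,f_3$, it contains no $a$- or $b$-variable, and so has size at most $3$. If it contains exactly one of them, it has size at most $5$. If it contains none, it consists of $a$-variables alone, of $b$-variables alone, or of variables of a single index, and so has size at most $6$. Allowing for $f_0$, we get $\alpha=7$. Thus $\Sigma_1\ll(\log T)^7$.

\subsection{Proof of Proposition \ref{main}: $y_1y_2\ge T^\sigma y_3^2$}

Here $|d_1d_2|\ll T^{2-2\sigma}y_3^{-4}$. We have $|d_3|\gg T/y_3^2$ if $j\ne3$, and $|d_3|\gg\theta T/y_3^2$ if $j=3$. In either case (\ref{W}) gives
$$
W(u,v)\ll\frac{\theta^{2/5}}{\theta'}\cdot\frac{y_3}{T|d_1d_2|^{1/2}}.
$$
We use the inequality $\tau(vd)\le\tau(d_1)\tau(d_2)\tau(vd_3)$. For fixed $d_1,d_2,y_3$, we sum the last factor by Lemmas \ref{erdos} and \ref{binary}. The error terms total
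$$
\ll T^{3\delta-1}\sum_{y_3\le T}y_3\sum_{|d_1d_2|\ll T^{2-2\sigma}y_3^{-4}}|d_1d_2|^{-1/2}\ll T^{-\sigma/2}.
$$
The main terms total
$$
\ll\theta^{2/5}\sum_{d_1,d_2}\frac{\tau(d_1)\tau(d_2)}{|d_1d_2|}\prod_{p\le T}(1+g_2(p))\sum_{y_3\le T}\frac{r_2(y_3)}{y_3}.
$$
In the last sum $\gcd(y_3,d_1d_2)\mid M$. On bounding that sum by its Euler product, we obtain $O(\theta^{2/5}\Sigma_2)$, where
$$
\Sigma_2=\sum_{d_1,d_2}\frac{\tau(d_1)\tau(d_2)}{|d_1d_2|^s}\prod_{p\nmid Md_1d_2}\Big(1+\frac{3+2\chi(p)+\chi'(p)}{p^s}\Big).
$$
Here $d_1,d_2$ run over square-free integers with $\gcd(d_1,d_2)\mid M$.

We expand as before. The divisor functions give four variables. The Euler product gives three isolated variables, and three more which are each joined to the first four. There are no other edges. Again $\alpha=7$, and Lemma \ref{graph} gives $\Sigma_2\ll(\log T)^7$.

\subsection{Proof of Proposition \ref{main}: the remaining range}\label{s:last}

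We now have $T^{1-\sigma}<Y<T^{1+\sigma}$ and $y_3^2\le y_1y_2<T^\sigma y_3^2$. So each $y_i$ has size $T^{1/3+O(\sigma)}$, and $d_i\ll T^{1/3+O(\sigma)}$. All $O$-constants in the exponents are absolute. Fix dyadic ranges $Y_i\le y_i<2Y_i$, and put $Y_0=Y_1Y_2Y_3$. We claim that for $k\le T^\delta$, the number of pairs in these ranges with $k\mid vd$ is
\begin{equation}\label{claim}
\ll\frac{4^{\omega(k)}}k\cdot\frac{\theta T^2}{Y_0}+T^{1-\sqrt\sigma/3}.
\end{equation}

There are $O(Y_3T^{-\sqrt\sigma/2})$ values of $y_3$ whose square-full part exceeds $T^{\sqrt\sigma}$. By Lemma \ref{lines}, each $\ma y$ accounts for at most $T^{O(\sigma)}$ pairs. These $y_3$ therefore contribute $O(T^{1-\sqrt\sigma/2+O(\sigma)})$.

Fix any other $y_3$, and a factorisation (\ref{fac}). Write $y_3=qy^\sharp$, where $q$ is the product of the primes $p\,\|\,y_3$ with $p\nmid kM$. Then $y^\sharp\le kMT^{\sqrt\sigma}$. By (\ref{gcd}), $q$ is coprime to $d_1d_2y_1y_2$, and both $\gcd(y_1,y_2)$ and $\gcd(d_1,d_2)$ divide $M$. By (\ref{key}), the vectors $\ma x=(y_1,y_2)$ and $\ma z=(d_2,d_1)$ satisfy (\ref{cong}) with $c\equiv-c_1/c_2\pmod{q^2}$. They also determine $(u,v)$. We shall apply Proposition \ref{crit} with $K=k(y^\sharp)^2$. Both $K$ and a suitable $R$ are at most $T^{O(\sqrt\sigma)}$.

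Let $\mc W$ be the set of residues modulo $K$ of the vectors $(\ma x,\ma z)$ that occur. We have $k_2\mid d_2$. Once $y_1,y_2,d_2$ are given, $d_1$ is subject to $k_1\mid d_1$ and to the congruences (\ref{two}), with $y^\sharp$ in place of $y_3$. By (\ref{gcd}), the three moduli are pairwise coprime, $\gcd(y_1,k_0)=1$, and $\gcd(c_1y_1^2,k_3(y^\sharp)^2)\ll1$. Hence
$$
\frac{\#\mc W}{K^4}\ll\frac1{k(y^\sharp)^2}.
$$

Let $\mc R$ be the set of real $(y_1,y_2,d_2,d_1)$ such that $Y_h\le y_h\le2Y_h$ for $h=1,2$, and
$$
(d_1y_1^2,d_2y_2^2)=(\ell_1(u,v),\ell_2(u,v))
$$
for some real $u,v$ with $|u|,|v|\le T$ and $|\ell_j|\le\theta T$. A displacement of size $q^{1-\gamma}$ changes $y_h$ by $o(Y_h)$. It changes $d_hy_h^2$ by $O(T^{1-\gamma/3+O(\sigma)})$, which is $O(\theta T)$ if $\sigma$ is small. Hence $\vol(\mc R^+)\ll\theta T^2/(Y_1Y_2)$.

Proposition \ref{crit} now bounds the number of pairs by
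$$
\ll\frac{\theta T^2}{kY_1Y_2y_3^2}+T^{(2-\gamma)/3+O(\sqrt\sigma)}.
$$
We sum this over $y_3$ and over the factorisations of $k$. The result is (\ref{claim}), provided that $\sigma$ is small enough in terms of the absolute constant $\gamma$.

By (\ref{claim}), Lemma \ref{erdos} and the second bound in (\ref{W}), each choice of $Y_1,Y_2,Y_3$ contributes
$$
\ll\theta^{1/2}(\log T)^4+T^{-\sqrt\sigma/3+O(\sigma)}\ll\theta^{1/2}(\log T)^4,
$$
for small $\sigma$. There are $O((\log T)^3)$ such choices. This finishes the proof of Proposition \ref{main}, and with it the proof of the theorem.

\end{document}
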